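# Purely absolutely continuous spectrum for strong invariant potentials on trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Schrödinger operators on the regular tree with branching number $K$ whose potential is an arbitrary invariant random field. No independence, mixing or regularity is assumed. We prove that the entire spectrum is almost surely purely absolutely continuous if the oscillation of the potential is less than $K^{3/4}-2K^{1/2}-K^{1/4}$. For large $K$ this far exceeds the width of the free spectrum. Invariance cannot be dropped, even on non-regular trees. For the label invariant operators on trees of finite cone type we construct a potential, vanishing at infinity, which destroys all absolutely continuous spectrum at every non-zero coupling. This answers a question of Keller.

## 0 Introduction

Regular trees were the first graphs on which absolutely continuous spectrum was shown to survive homogeneous disorder. Klein [Kl] proved this for small i.i.d. potentials, and other proofs were found in [ASW, FHS1]. Keller's thesis [K], see also [KLW], carried the result over to trees of finite cone type.

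On the tree with branching number $K$ the free spectrum is $[-2\sqrt K,2\sqrt K]$, and Arras and Bordenave [AB] allow disorder of size $c\sqrt K$. For potentials with a regular density, Aizenman and Warzel [AW1, AW2] discovered a resonance mechanism. It reaches the band edges and produces absolutely continuous spectrum up to disorder of order $K\log K$, see [Ba, AgL]. Extended states for independent potentials have recently been obtained also on a hyperbolic lattice [BO] and on $\mathbb Z^d$ [O].

These results rest on independence or on a substitute for it. In [K] the potentials on disjoint forward trees are independent. In [ASW] their joint law dominates a multiple of the product law. A special strongly correlated model is treated in [FHS2]. Some hypothesis is needed, since arbitrarily small radial potentials can remove the absolutely continuous spectrum of a regular tree [ASW, Appendix A].

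This raises the question whether extended states are due to independence or only to the homogeneity of the potential. On $\mathbb Z$ homogeneity does not help, as generic ergodic potentials have singular spectrum [AD]. On regular trees periodic potentials have purely absolutely continuous spectrum [Ao, ABS]. We know of no published result for general invariant potentials.

We show that on trees of large degree homogeneity alone suffices, far outside the perturbative regime, see Theorem 1. The result covers all energies, including band edges and Lifshitz tails. Theorem 2 shows that without homogeneity the absolutely continuous spectrum of non-regular trees is as fragile as that of regular ones.

The proof of Theorem 1 runs as follows. Singular spectrum forces the Green function above a level $u$ on a set of energies of measure of order $1/u$. From a vertex where this happens, the $\ell^1$-norm of the Green function on spheres grows at a deterministic rate $\rho$. Such vertices have positive density, so the paths issuing from them must collide. Every collision carries flux from one of them to another, and the total flux is bounded. These facts are incompatible when $\rho>K^{1/4}$.

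The idea that resonances and $\ell^1$-growth force delocalization is due to [AW1]. There the resonances are created by varying an independent site potential, whereas we vary the energy. Flux decompositions of the imaginary part of the Green function are used in [ASW, AW1]. Degenerate singular spectrum needs a separate argument. We treat it by a weighted version of the counts that Aomoto [Ao] and Salez [Sa] used for eigenvalues.

Section 1 states the results and Section 2 collects the tools. Theorem 1 is proven in Section 3 and Theorem 2 in Section 4. Section 5 lists what remains open.

## 1 Models and results

### 1.1 Invariant potentials

Let $\mathcal T$ be the tree in which every vertex has $K+1$ neighbors. Let $\mathcal V$ be its vertex set and $o$ a fixed vertex. For a bounded potential $v:\mathcal V\to\mathbb R$ let

$$(H\varphi)(x)=\sum_{y\sim x}\varphi(y)+v_x\varphi(x),\qquad\varphi\in\ell^2(\mathcal V).$$

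**Definition 1.1.** A random potential $v$ is *invariant* if it satisfies the mass transport principle

$$\mathbb E\sum_xF(v,o,x)=\mathbb E\sum_xF(v,x,o)\tag{MT}$$

for every measurable $F\ge0$ that is unchanged when an automorphism of $\mathcal T$ is applied to all three arguments.

In other words, the marked rooted tree is unimodular. Whatever holds almost surely at $o$ then holds almost surely at every vertex. Moreover, (MT) persists when i.i.d. labels are added. See [AL] for these facts and for the following examples.

**Example 1.2.** (1.) Every potential whose law is preserved by all automorphisms is invariant. This includes i.i.d. potentials with an arbitrary single-site law.

(2.) Let $\mathcal T$ be the Cayley tree of a free group which acts on a probability space and preserves the measure. Sampling any bounded measurable function along orbits gives an invariant potential. This includes quasi-periodic and limit-periodic potentials.

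(3.) Take finite $(K+1)$-regular graphs of growing girth and let an adversary choose uniformly bounded potentials on them. Every local limit is invariant.

**Theorem 1.** (Invariant potentials.) *Let $K\ge16$ and $\Lambda_K=K^{3/4}-K^{1/4}$. Let $v$ be an invariant potential with values in $[v_-,v_+]$. Then almost surely $H$ has no singular spectrum in the interval*

$$(v_+-\Lambda_K,\;v_-+\Lambda_K).$$

*In particular, if*

$$v_+-v_-<K^{3/4}-2K^{1/2}-K^{1/4},$$

*then almost surely the whole spectrum of $H$ is purely absolutely continuous.*

The second statement follows from the first because $\sigma(H)\subseteq[v_--2\sqrt K,\,v_++2\sqrt K]$. The bound in it is positive for $K\ge34$.

### 1.2 Decaying potentials

Let $L$ be a label invariant operator in the sense of [K, Sections 1.1 and 1.2]. It acts on a rooted tree whose vertices carry finitely many labels. The label of $x$ determines the diagonal entry at $x$, the labels of the forward neighbors, and the hopping strengths to them. The substitution matrix is assumed to be primitive, with positive diagonal, and not that of a half-line.

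If $L$ is a non-regular tree operator, small radial potentials do not destroy its absolutely continuous spectrum [K, Theorem 2]. Question 6 of [K] asks whether some other potential does so at every coupling.

**Theorem 2.** (Decaying potentials.) *For every label invariant operator $L$ there is a potential $v$ with values in $[-1,1]$, vanishing at infinity, such that $\sigma_{\rm ac}(L+\lambda v)=\emptyset$ for all real $\lambda\neq0$.*

## 2 Basic concepts

Throughout, $z=E+i\eta$ lies in the upper half plane $\mathbb H$. At real energies, functions on $\mathbb H$ stand for their boundary values. Lebesgue measure is denoted by $|\cdot|$.

### 2.1 Recursion relations for the Green functions

A directed edge $e=(x,y)$ has tail $e^-=x$ and head $e^+=y$. Its *successors* are the $K$ edges $(y,w)$ with $w\ne x$.

Let $G_{xy}=\langle\delta_x,(H-z)^{-1}\delta_y\rangle$ and $G_x=G_{xx}$. For $e=(x,y)$ let $\Gamma_e=\Gamma_{xy}$ be the Green function at $y$ of the restriction of $H$ to the component of $y$ after the edge is deleted. The functions $G_x$ and $\Gamma_e$ are the Borel transforms of probability measures $\mu_x$ and $\sigma_e$. Their boundary values are finite and non-zero almost everywhere.

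The standard recursion formulas read

$$\frac1{G_x}=v_x-z-\sum_{y\sim x}\Gamma_{xy},\qquad\frac1{\Gamma_{xy}}=v_y-z-\sum_{w\sim y,\,w\ne x}\Gamma_{yw}.\tag{2.1}$$

Moreover, $\tau_{xy}:=G_{xy}/G_x$ is the product of the numbers $-\Gamma_e$ along the path from $x$ to $y$. Put

$$\omega_{xy}=\tau_{xy}\tau_{yx}=\frac{G_{xy}^2}{G_xG_y}.$$

Then $\omega_{xw}=\omega_{xy}\omega_{yw}$ whenever $y$ lies on the path from $x$ to $w$. For neighbors, (2.1) gives $1/G_x=1/\Gamma_{yx}-\Gamma_{xy}$, and hence

$$G_y=\Gamma_{xy}+\Gamma_{xy}^2G_x,\qquad\omega_{xy}=1-\frac1{1+G_x\Gamma_{xy}}.\tag{2.2}$$

### 2.2 The flux

Define

$$Y_x=\eta+\sum_{y\sim x}\operatorname{Im}\Gamma_{xy}=\frac{\operatorname{Im}G_x}{|G_x|^2},\qquad\pi_{xy}=\frac{\operatorname{Im}\Gamma_{xy}}{Y_x}\quad(y\sim x).$$

Thus $\pi_{xy}$ is the share of the flux from $x$ that leaves through $y$.

**Lemma 2.1.** (Flux.)

*(1.) Let $\mathcal A$ be a set of edges pointing away from $x$, none of which lies beyond another. Then*

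$$\eta+\sum_{e\in\mathcal A}|\tau_{xe^-}|^2\operatorname{Im}\Gamma_e\le Y_x.$$

*(2.) Let $x\ne y$, and let $x'$ and $y'$ be the neighbors of $x$ and $y$ on the path between them. Put $\Pi_{xy}=|\tau_{xy'}|^2\operatorname{Im}\Gamma_{y'y}/Y_x$. Then $\Pi_{xy}\le\pi_{xx'}$, the sum of $\Pi_{xy}$ over any sphere about $x$ is at most one, and*

$$\Pi_{xy}\Pi_{yx}=|\omega_{xy}|^2(1-\pi_{xx'})(1-\pi_{yy'}).$$

*(3.) For $x\sim y$ we have $|\Gamma_{xy}|^2Y_y\ge\min\{1,|\omega_{xy}|^2\}\,Y_x$.*

*Proof.* Taking imaginary parts in (2.1) gives

$$\operatorname{Im}\Gamma_{xy}=|\Gamma_{xy}|^2(Y_y-\operatorname{Im}\Gamma_{yx}).\tag{2.3}$$

Iterating this identity and dropping positive terms proves (1.) and the two inequalities in (2.). By (2.3) we also have $\Pi_{xy}=|\tau_{xy}|^2(1-\pi_{yy'})Y_y/Y_x$, which gives the identity in (2.). Finally, (2.3) for both orientations yields

$$|\Gamma_{xy}|^2Y_y=\operatorname{Im}\Gamma_{xy}+|\omega_{xy}|^2(Y_x-\operatorname{Im}\Gamma_{xy}),$$

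and (3.) follows. ∎

### 2.3 Weak type bounds

Let $P_z$ be the harmonic measure on $\mathbb R$ seen from $z$. The following bounds are classical.

**Lemma 2.2.** (Weak type bounds.) *Let $F:\mathbb H\to\mathbb H$ be analytic and $s>0$. Then $P_z(|F|\ge s)\le2|F(z)|/s$. If $F$ is the Borel transform of a probability measure, then $|\{E:|F(E+i\eta)|\ge s\}|\le2\pi/s$ for all $\eta>0$.*

*Proof.* The harmonic function $\operatorname{Re}\,[F/(F+is)]$ takes values in $[0,1]$. It is at least $1/2$ where $|F|\ge s$, and it is at most $|F|/s$. This proves the first bound. For the second, apply the first to $F(\cdot+i\eta)$ at $z=iy$ and let $y\to\infty$. ∎

### 2.4 A Markov chain on the directed edges

Until the end of Section 3 we fix a compact interval $I\subset(v_+-\Lambda_K,v_-+\Lambda_K)$. Choose $\Lambda<\Lambda_K$ and $\eta_0>0$ such that $|v_x-z|\le\Lambda$ for all $x$ and all $z\in I+i[0,\eta_0]$. Let $\rho$ be the positive solution of

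$$\rho^2+\Lambda\rho=K.$$

The inequality $\Lambda<\Lambda_K$ says precisely that $\rho>K^{1/4}$. In particular, $\rho>2$.

Given $z$, *the chain* moves from an edge $e$ to a successor $f$ with probability proportional to $1+\rho|\Gamma_f|$.

**Lemma 2.3.** (Growth.) *Let $z\in I+i(0,\eta_0]$. Start the chain at an edge with tail $h$. The probability $p(e)$ that it is at $e$ after $n$ steps satisfies*

$$p(e)\le\rho^{-n}\big(|\tau_{he^-}|+\rho|\tau_{he^+}|\big).$$

*Proof.* Write $N(e)=|\tau_{he^-}|(1+\rho|\Gamma_e|)$ for the bracket. By (2.1), summation over the successors of $e$ gives

$$\sum_f(1+\rho|\Gamma_f|)\ge K+\rho\big(|\Gamma_e|^{-1}-\Lambda\big)=\rho\,\frac{1+\rho|\Gamma_e|}{|\Gamma_e|}.$$

So the step from $e$ to $f$ has probability at most $N(f)/(\rho N(e))$. Multiply these bounds and use that $N\ge1$ at the initial edge. ∎

## 3 Invariant potentials

In this section we prove Theorem 1. We define a set of resonant energies and estimate its measure in two ways. The upper bound is proven in Subsection 3.2. The lower bound, which holds in the presence of singular spectrum, occupies Subsections 3.3 to 3.5.

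### 3.1 The ingredients of the proof

**Definition 3.1.** (Resonant energies.) Let $A,k\in\mathbb N$ and $\delta,u>0$. We call $z$ *resonant* if there are four distinct edges $e_1,\dots,e_4$ pointing away from $o$, whose tails $x_1,\dots,x_4$ lie on one sphere about $o$ of radius at most $A$, such that for each $i$:

- (R1) $|G_{x_i}|>u$.
- (R2) The product of $\min\{1,|\omega_{xy}|^2\}$ over the edges $(x,y)$ of the path from $o$ to $x_i$ exceeds $3/4$.
- (R3) With probability larger than $\delta$, the chain started at $e_i$ satisfies $|\omega_{x_iy}|>3/4$ for the heads $y$ of its first $k+1$ edges.

These are open conditions on the values of finitely many Green functions. They also make sense for boundary values. Let $R(A,\delta,k,u)$ be the random set of resonant real energies in $I$.

**Proposition 3.2.** (Resonances are rare.) *For all $A,\delta$ there is $C$ such that for all $k$ and $u$*

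$$\mathbb E\,|R(A,\delta,k,u)|\le\frac Cu\Big(\frac{K^{1/4}}\rho\Big)^k.$$

Let $\mu_o^s$ be the singular part of $\mu_o$, and let $I^\circ$ be the interior of $I$.

**Proposition 3.3.** (Singular spectrum creates resonances.) *If $\mathbb E\mu_o^s(I^\circ)>0$, then there are $A,\delta$ and $c>0$ such that for every $k$*

$$\liminf_{u\to\infty}\,u\,\mathbb E\,|R(A,\delta,k,u)|\ge c.$$

*Proof of Theorem 1.* Since $\rho>K^{1/4}$, the two bounds contradict each other for large $k$. Hence $\mu_o^s(I^\circ)=0$ almost surely. By invariance the same holds at every vertex. Now exhaust $(v_+-\Lambda_K,v_-+\Lambda_K)$ by countably many intervals $I$. ∎

### 3.2 Colliding paths

*Proof of Proposition 3.2.* By openness and Fatou's lemma it suffices to bound the expected measure of the set of $E\in I$ for which $E+i\eta$ is resonant, uniformly in $\eta\in(0,\eta_0]$. Fix $\eta$ and write $\langle f\rangle=\mathbb E\int_If\,dE$. The constants $C$ below do not depend on $\eta,u,k$ or $n$.

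Call an edge $(h,h_1)$ a *source* if $|G_h|>u$ and $\pi_{hh_1}\le1/3$. We grow non-backtracking paths from all sources at once. A path of generation $n$ has $n+1$ edges.

- The sources are the living paths of generation $0$.
- At each vertex $y$, compare the living paths of generation $n$ that end in $y$. One for which $|\omega_{hy}|$ is maximal *survives*, where $h$ is the starting vertex of the path. Ties are broken by i.i.d. labels. The other paths are *removed*.
- The $K$ extensions of each survivor are the living paths of generation $n+1$.

Let $\mathcal R_n$ be the family of paths removed in generation $n$. For a path $\gamma$, let $p(\gamma)$ be the probability that the chain started at its first edge follows $\gamma$. For an invariantly defined family $\mathcal F$ of paths, $\langle\sum_{\mathcal F}f\rangle$ denotes the average of the sum over the paths that start at $o$. By (MT) we may equally sum over those that end at $o$.

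By construction, every edge is the last edge of at most one living path of a given generation. So a removed path from $h$ to $y$ and the survivor from $h'$ to $y$ arrive from different directions. Together they form the path from $h$ to $h'$, which has length $2n+2$ and begins with a source at either end. The removed path is determined by the pair $(h,h')$. By the rule for survival and Lemma 2.1 (2.),

$$|\omega_{hy}|^2\le|\omega_{hh'}|\le\tfrac32\sqrt{\Pi_{hh'}\Pi_{h'h}}\le\tfrac34(\Pi_{hh'}+\Pi_{h'h})\le\tfrac12.\tag{3.1}$$

*Claim 1: $\langle\sum_{\mathcal R_n}p\rangle\le Cu^{-1}(K^{1/4}/\rho)^n$.*

Proof of Claim 1. By (3.1), (MT), Lemma 2.1 (2.) and Lemma 2.2,

$$\Big\langle\sum_{\mathcal R_n}|\omega_{hh'}|\Big\rangle\le\tfrac32\big\langle\mathbf 1_{\{|G_o|>u\}}\big\rangle\le\frac Cu.\tag{3.2}$$

For a path with last edge $(x,y)$ put $\ell=|G_x|+|G_y|+|\Gamma_{xy}|^{-1}$. Counting paths by their starting point bounds the average number of paths in $\mathcal R_n$ by $CK^n/u$. Counting them by their last edge bounds the average number with $\ell>s$ by $C/s$ for all $s>0$. Here we use Lemma 2.2, the bound $|\Gamma_e|^{-1}\le\Lambda+\sum_f|\Gamma_f|$ and the boundedness of $I$. Consequently,

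$$\Big\langle\sum_{\mathcal R_n}\ell^{2/3}\Big\rangle\le C\int_0^\infty s^{-1/3}\min\Big\{\frac{K^n}u,\frac1s\Big\}\,ds\le C\Big(\frac{K^n}u\Big)^{1/3}.\tag{3.3}$$

Next, by the definition of $\omega$ and by (2.2),

$$|\tau_{hy}|^2=\frac{|\omega_{hy}|\,|G_y|}{|G_h|},\qquad|\tau_{hx}|^2=\frac{|\tau_{hy}|^2}{|\Gamma_{xy}|^2}=\frac{|\omega_{hy}|\,|G_x+\Gamma_{xy}^{-1}|}{|G_h|}.$$

Thus Lemma 2.3 and (3.1) give, for a removed path,

$$p\le C\rho^{-n}u^{-1/2}\,\ell^{1/2}\,|\omega_{hh'}|^{1/4}.$$

Hölder's inequality with (3.2) and (3.3) now yields

$$\Big\langle\sum_{\mathcal R_n}p\Big\rangle\le C\rho^{-n}u^{-1/2}\Big(\frac{K^n}u\Big)^{1/4}u^{-1/4}.$$

This is Claim 1.

*Claim 2: The family $\mathcal S_k$ of survivors of generation $k$ satisfies $\langle\sum_{\mathcal S_k}p\rangle\le Cu^{-1}(K^{1/4}/\rho)^k$.*

Proof of Claim 2. For $m>k$ we have

$$\Big\langle\sum_{\mathcal S_k}p\Big\rangle=\sum_{n=k+1}^m\Big\langle\sum_{\mathcal R_n}p\Big\rangle+\Big\langle\sum_{\mathcal S_m}p\Big\rangle.$$

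At most one survivor of generation $m$ ends at $o$. Since $|\tau_{hy}|\le1/(\eta u)$, Lemma 2.3 gives $p\le C\rho^{-m}/(\eta u)$ for it. So the last term tends to zero as $m\to\infty$, and Claim 1 applies to the others. This proves Claim 2.

Now let $E+i\eta$ be resonant. By (R2) and Lemma 2.1 (3.) we have $|\tau_{ox_i}|^2Y_{x_i}\ge\frac34Y_o$. Lemma 2.1 (1.) then gives $\sum_{i=1}^4\pi_{e_i}\le4/3$. Hence some $e_i$ has $\pi_{e_i}\le1/3$, and by (R1) it is a source.

Since $(3/4)^2>1/2$, estimate (3.1) shows that the paths described in (R3) are not removed in generations $0,\dots,k$. So there is a vertex within distance $A$ of $o$ from which paths in $\mathcal S_k$ of total weight larger than $\delta$ start. By (MT), the expected measure of the resonant energies is at most $\delta^{-1}\langle\sum_{\mathcal S_k}p\rangle$ times the size of a ball of radius $A$. Claim 2 finishes the proof. ∎

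### 3.3 Blocks and cuts

We use the following theorem of Poltoratski [P], see also [JL]. The statements about imaginary parts are classical.

> Let $\nu$ be a finite positive measure on $\mathbb R$ with singular part $\nu^s$ and Borel transform $\Phi$. Let $f\in L^1(\nu)$ be real and let $F$ be the Borel transform of $f\nu$. Then, for $\nu^s$-almost every $E$, as $\eta\downarrow0$,
> $$\operatorname{Im}\Phi\to\infty,\qquad F/\Phi\to f(E),\qquad\operatorname{Im}F/\operatorname{Im}\Phi\to f(E).$$

For given $v$, let $\nu$ be a combination of all $\mu_x$ and $\sigma_e$ with positive summable coefficients. Put

$$a_x=\frac{d\mu_x}{d\nu},\qquad r_{xy}=\frac{d\sigma_{xy}}{d\nu}.$$

In this subsection and the next, statements hold for $\nu^s$-almost every $E\in I$, and limits refer to $\eta\downarrow0$. An integral against $\nu^s$ of an expression that is homogeneous of degree one in these densities does not depend on the coefficients. So (MT) applies to such integrals.

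A *block* is a connected component of $\{x:a_x>0\}$. A *cut* of a block is an edge $e=(x,y)$ with $x$ in the block and $a_y=0$. For a cut we put

$$b_e=r_{yx},\qquad b'_e=\sum_{w\sim y,\,w\ne x}r_{yw},\qquad\kappa_e=\frac{b_e}{b_e+b_e'}.$$

**Lemma 3.4.** (Blocks and cuts.)

*(1.) If $a_x>0$ and $y\sim x$, then $\Gamma_{xy}$ has a real limit $\gamma_{xy}$, and $a_y=\gamma_{xy}^2a_x$.*

*(2.) For a cut $e$ we have $b_e,b_e'>0$ and $a_{e^-}=\kappa_eb'_e=(1-\kappa_e)b_e$. Summed over the cuts with a given head, $\sum b'_e\le K\sum b_e$.*

*(3.) Summed over the cuts of a block, $\sum\kappa_e\le1$. The inequality is strict if the block is a single vertex.*

*Proof.* (1.) The function $G_{xy}$ is the Borel transform of a real measure that is absolutely continuous with respect to $\nu$. So $\Gamma_{xy}=-G_{xy}/G_x$ has a real limit. Now divide the first identity in (2.2) by $\Phi$.

(2.) Fix a vertex $y$ and a Borel set $S$ on which $a_y=0$. The range of $\mathbf 1_S(H)$ is invariant under $H$ and consists of functions vanishing at $y$. On this range $H$ agrees with the operator $H'$ obtained by deleting $y$. Hence $\mathbf 1_S(H)\le\mathbf 1_S(H')$. It follows that $r_{yw}\ge a_w$ for $w\sim y$ wherever $a_y=0$.

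Let $y$ be the head of a cut $(x,y)$. Then $R=\sum_{w\sim y}r_{yw}\ge a_x>0$, and $\Phi G_y\to-1/R$ by (2.1). Dividing $G_w=\Gamma_{yw}+\Gamma_{yw}^2G_y$ by $\Phi$ gives

$$a_w=r_{yw}(1-r_{yw}/R)\qquad(w\sim y).$$

For $w=x$ this is the first assertion. The formula also shows that $(w,y)$ is a cut whenever $r_{yw}>0$. So if $m\le K+1$ cuts have head $y$, then $\sum b_e=R$ and $\sum b_e'=(m-1)R$.

(3.) Let $x$ be in the block. Apply Lemma 2.1 (1.) to finitely many of its cuts and multiply by $|\Phi|^2/\operatorname{Im}\Phi$. We have $|\tau_{xe^-}|^2\to a_{e^-}/a_x$ by (1.). Moreover, by (2.1) and (2.3),

$$\frac{|\Phi|^2}{\operatorname{Im}\Phi}\,Y_x\to\frac1{a_x},\qquad\frac{|\Phi|^2}{\operatorname{Im}\Phi}\operatorname{Im}\Gamma_e\to\frac1{b'_e}.$$

Finally, $\eta|\Phi|^2/\operatorname{Im}\Phi\to\nu(\{E\})$ if $E$ is an atom of $\nu$. Therefore

$$a_x\,\nu(\{E\})+\sum_e\kappa_e\le1.$$

If the block is $\{x\}$, then all $\gamma_{xy}$ vanish and $1/G_x\to0$. So $E=v_x$ by (2.1). Those of the countably many points $v_x$ that are not atoms form a $\nu$-null set. Hence $\nu(\{E\})>0$. ∎

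### 3.4 Escape from a block

Inside a block the chain is defined with the limits $\gamma_f$ in place of $\Gamma_f$. We stop it when it reaches a cut. An edge with both ends in a block *escapes* if the chain started there is never stopped with positive probability.

**Lemma 3.5.** (Escape.) *Let $\mathbb E\mu_o^s(I^\circ)>0$. Then, with positive probability, there is a set of energies in $I^\circ$ of positive $\mu^s_o$-measure at which some edge with tail $o$ escapes.*

*Proof.* Suppose not. By invariance, almost surely no edge escapes for $\nu^s$-almost every $E\in I^\circ$. Then every block has cuts. For a block, put $s_e=\sqrt{a_{e^-}}$ and sum over its cuts:

$$S=\sum s_e,\qquad B=\sum b_e,\qquad B'=\sum b_e'.$$

*Claim: If $B'<\infty$, then $KB<B'$.*

Proof of the claim. By Lemma 3.4 we have $b'_f=s_f^2/\kappa_f$ and $b_e=s_e^2/(1-\kappa_e)$. The Cauchy–Schwarz inequality gives $S^2\le B'<\infty$ and

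$$(S-s_e)^2\le\Big(\sum_{f\ne e}\kappa_f\Big)\sum_{f\ne e}b'_f\le(1-\kappa_e)\sum_{f\ne e}b_f'.\tag{3.4}$$

Suppose first that the block is a single vertex. It has $K+1$ cuts with equal $s_e$, and the last inequality in (3.4) is strict. So $K^2b_e<\sum_{f\ne e}b'_f$. Summing over $e$ gives $KB<B'$.

Now let the block have at least two vertices, and let $x$ be one of them. Each edge with tail $x$ that is a cut contributes $\sqrt{a_x}$ to $S$. Let $(x,y)$ be an edge inside the block. The chain started there reaches a cut almost surely, after at least one step. In the limit, Lemma 2.3 bounds the probability of reaching the cut $e$ by $\rho^{-1}s_e/\sqrt{a_x}$. So the cuts beyond $(x,y)$ contribute at least $\rho\sqrt{a_x}>2\sqrt{a_x}$ to $S$.

At least one of the $K+1$ edges at $x$ is of the second kind. Hence $S\ge(K+2)s_e$ for every cut $e$. By (3.4),

$$B\le B'\sum_e\frac{s_e^2}{(S-s_e)^2}\le B'\,\frac{K+2}{(K+1)^2}\sum_e\frac{s_e}S<\frac{B'}K.$$

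This proves the claim.

Summing over the cuts with tail $o$, let

$$J=\mathbb E\int_{I^\circ}\sum_{e^-=o}b_e\,d\nu^s,\qquad J'=\mathbb E\int_{I^\circ}\sum_{e^-=o}b'_e\,d\nu^s.$$

Since the $\sigma_e$ are probability measures, $J\le K+1$. By (MT) we may sum over the cuts with head $o$ instead. So Lemma 3.4 (2.) gives $J'\le KJ<\infty$.

We apply (MT) once more, now inside the blocks. Let $\kappa\in(0,1]$ be the sum of the $\kappa_e$ over the cuts of a block. Each cut $f$ sends the fraction $\kappa_e/\kappa$ of $b_f$ to each cut $e$ of its block, and likewise for $b_f'$. This gives

$$J=\mathbb E\int_{I^\circ}\sum_{e^-=o}\frac{\kappa_e}\kappa\,B\,d\nu^s,\qquad J'=\mathbb E\int_{I^\circ}\sum_{e^-=o}\frac{\kappa_e}\kappa\,B'\,d\nu^s,$$

where $B$, $B'$ and $\kappa$ belong to the block of $o$. In particular, $B'$ is finite almost everywhere on the set where $o$ is the tail of a cut.

If this set had positive measure, the claim would give $J'>KJ$. So it is a null set, and by invariance there are no cuts at all. Then there are no blocks, that is, $\mathbb E\mu_o^s(I^\circ)=0$. This is a contradiction. ∎

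### 3.5 From singular energies to resonances

*Proof of Proposition 3.3.* We first find four escaping edges.

The function $\sum_xK^{-2d(o,x)}a_x$ is $\nu$-integrable. So $a_x$ grows at most exponentially in $d(o,x)$, for almost every $E$. Suppose the chain followed some fixed infinite path inside a block with positive probability. Then the transition probabilities along this path would tend to one. This forces $|\gamma_e|\to\infty$ along the path, so $a_x$ would grow superexponentially by Lemma 3.4 (1.). Hence the law of the chain has no atoms on infinite paths inside a block.

Consequently, beyond an escaping edge there are four escaping edges of a common generation. By Lemma 3.5 we find $A,\delta$ and a measurable set $\mathcal P$ of pairs $(v,E)$ with $E\in I^\circ$ such that:

- the sections $\mathcal P_v$ satisfy $\mathbb E\mu_o^s(\mathcal P_v)>0$;
- for $(v,E)\in\mathcal P$ the block of $o$ contains four edges $e_i$ with tails $x_i$, placed as in Definition 3.1;
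- each $e_i$ escapes with probability larger than $\delta$, and $a_{x_i}>\delta a_o$.

Fix $k$ and $(v,E)\in\mathcal P$. Let $\mathcal E$ be the finite set of edges pointing away from $o$ whose tail lies in the block of $o$, within distance $A+k+1$ of $o$.

*Claim: There is $\varepsilon=\varepsilon(v,E,k)>0$ such that, for $u>1/\varepsilon$, a point $z$ is resonant whenever*

$$|G_o(z)|>u/\delta\qquad\text{and}\qquad|\Gamma_e(z)-\gamma_e|<\varepsilon\ \text{ for all }e\in\mathcal E.\tag{3.5}$$

*Here $z$ may be a real point at which all boundary values are finite and non-zero.*

Proof of the claim. Let $G_o\to\infty$ and $\Gamma_e\to\gamma_e$ for $e\in\mathcal E$. Inside the block we have $\gamma_e\ne0$. So (2.2) shows by induction along paths that $G_y/G_o\to a_y/a_o$ and $\omega_{xy}\to1$ for the edges $(x,y)\in\mathcal E$ inside the block. This gives (R1) and (R2).

The probability that the chain started at $e_i$ stays in the block for $k$ steps is a continuous function of the $\Gamma_e$ with $e\in\mathcal E$. Its limit exceeds $\delta$. This gives (R3) and proves the claim.

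We have $|G_o(E+i\eta)|\le1/\eta$, and $|G_o(E+i\eta)|\to\infty$ as $\eta\downarrow0$. So there is a point $z_E=E+i\eta_E$ with

$$|G_o(z_E)|=32u/\delta,\qquad\eta_E\le\delta/(32u).$$

Let $\mathcal P_{v,u}$ be the set of $E\in\mathcal P_v$ with $u>1/\varepsilon$ such that, for all $\eta\le\delta/(32u)$,

$$(E-\eta,E+\eta)\subset I\qquad\text{and}\qquad\sum_{e\in\mathcal E}|\Gamma_e(E+i\eta)-\gamma_e|\le\varepsilon/32.$$

These sets increase to $\mathcal P_v$ as $u\to\infty$.

Let $E\in\mathcal P_{v,u}$. Apply Lemma 2.2 to $-1/G_o$ and to the functions $\Gamma_e-\gamma_e$. It shows that the real points violating (3.5) have $P_{z_E}$-measure at most $1/16+1/16$. The interval $U_E=(E-\eta_E,E+\eta_E)$ has $P_{z_E}$-measure $1/2$, and the density of $P_{z_E}$ is at most $1/(\pi\eta_E)$. Hence

$$|R(A,\delta,k,u)\cap U_E|\ge\tfrac38\pi\eta_E\ge\eta_E.$$

On the other hand, the concentric interval $5U_E$ satisfies

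$$\mu_o(5U_E)\le26\,\eta_E\operatorname{Im}G_o(z_E)\le832\,\eta_E\,u/\delta.$$

By Vitali's covering lemma there is a disjoint family of intervals $U_E$ for which the $5U_E$ cover $\mathcal P_{v,u}$. Summing over this family and letting $u\to\infty$ gives

$$\liminf_{u\to\infty}\,u\,|R(A,\delta,k,u)|\ge\frac\delta{832}\,\mu_o^s(\mathcal P_v).$$

The right hand side does not depend on $k$. Taking expectations with Fatou's lemma finishes the proof. ∎

## 4 Decaying potentials

In this section we prove Theorem 2. We first open a gap at any given energy, and then place the resulting potentials in successive shells.

After a diagonal unitary transformation, $L$ is a real operator with diagonal entries $m_x$ and with hopping $t_y>0$ between a vertex $y$ and its parent. Let $S_x$ be the set of forward neighbors of $x$.

We use one result of [K], namely Theorem 3.1 there. It provides an open set $\Sigma$ with closure $\sigma(L)$ such that, for $E\in\Sigma$, the Green functions of the forward trees have boundary values $h_x\in\mathbb H$. These depend only on the label of $x$ and satisfy

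$$\frac1{h_x}=m_x-E-\sum_{y\in S_x}t_y^2h_y.$$

### 4.1 Opening a gap

**Proposition 4.1.** (Opening a gap.) *For every $E\in\mathbb R$ there are potentials $q$ of arbitrarily small supremum norm such that $E\notin\sigma(L+q)$.*

*Proof.* If $E\notin\sigma(L)$ there is nothing to do. Otherwise, after adding a small constant to the potential, we may assume $E\in\Sigma$. Write $h_x=|h_x|e^{i\theta_x}$, where $\theta_0\le\theta_x\le\pi-\theta_0$ for some $\theta_0>0$. Put

$$Y_x=\sum_{y\in S_x}t_y^2\operatorname{Im}h_y=\frac{\operatorname{Im}h_x}{|h_x|^2}.$$

Let $\varepsilon>0$ be small and $0<l\le\varepsilon/2$.

We choose real numbers $\zeta_x=\tan\alpha_x$ from the root outwards. If $x$ is the parent of $y$, define

$$\xi_y=\tan(\alpha_x-\theta_y),\qquad g_y=\operatorname{Re}h_y+\zeta_x\operatorname{Im}h_y=|h_y|\,\frac{\cos(\alpha_x-\theta_y)}{\cos\alpha_x}.$$

The root is given a fictitious parent with a fixed angle for which both cosines are non-zero. Given $\xi_x$, we take $\zeta_x$ of the same sign with

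$$(|\xi_x|-\varepsilon)_+\le|\zeta_x|\le(|\xi_x|-\varepsilon)_++l.$$

This choice can be made so that $|\xi_y|\le C_0/l$ for all $y\in S_x$, where $C_0\ge1$ is independent of $\varepsilon$ and $l$. Indeed, if $|\xi_x|$ exceeds a large constant, then $\alpha_x$ is within $\theta_0/2$ of $\pi/2$ modulo $\pi$, and every choice works. Otherwise the admissible $\alpha_x$ fill an interval of length at least a constant times $l$. In it we only have to keep away from the finitely many points $\pi/2+\theta_y$ modulo $\pi$.

We fix $l=\varepsilon/(8C_0)$. The numbers $\xi_x$, $\zeta_x$, $g_x$ and $1/g_x$ are then bounded.

Put $q_x=Y_x(\zeta_x-\xi_x)$, so that $|q_x|\le Y_x\varepsilon$. From $1/g_x=\operatorname{Re}(1/h_x)-Y_x\xi_x$ we obtain

$$\frac1{g_x}=m_x+q_x-E-\sum_{y\in S_x}t_y^2g_y.$$

This is equivalent to the factorization

$$L+q-E=(1+W)^*\,g^{-1}\,(1+W),$$

where $(W\varphi)(y)=t_yg_y\varphi(x)$ for $y\in S_x$, and $W\varphi$ vanishes at the root. It remains to show that $1+W$ is invertible.

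With $Q_x=Y_x(1+\xi_x^2)$, the definitions give

$$\sum_{y\in S_x}t_y^2g_y^2Q_y=c_xQ_x,\qquad c_x=\frac{1+\zeta_x^2}{1+\xi_x^2}.$$

If $|\xi_x|\ge2\varepsilon$, then $|\zeta_x|\le|\xi_x|-\varepsilon/2$, and so

$$1-c_x\ge\frac\varepsilon4\min\{|\xi_x|,|\xi_x|^{-1}\}\ge\frac{\varepsilon l}{4C_0}=2l^2.$$

If $|\xi_x|<2\varepsilon$, then $|\zeta_x|\le\max\{|\xi_x|,l\}$ and $c_x\le1+l^2$. In this case $|\alpha_x|\le2\varepsilon$, so for small $\varepsilon$ every $y\in S_x$ has $|\xi_y|\ge2\varepsilon$.

Thus $c_xc_y\le1-l^2$ whenever $y\in S_x$. Since $Q$ is bounded above and below, $\|W^n\|^2\le C(1-l^2)^{n/2}$. Hence $1+W$ is invertible. ∎

### 4.2 Proof of Theorem 2

Let $n\in\mathbb N$. By Proposition 4.1 and compactness, we can cover

$$[-n,n]\times\{\lambda:1/n\le|\lambda|\le n\}$$

by finitely many compact rectangles $I\times J$ of the following kind. There is a potential $q$ with $|q|\le1/n$ such that the spectra of $L+\lambda q$, $\lambda\in J$, stay at a fixed positive distance from $I$. List all these triples $(I_j,J_j,q_j)$, $j\in\mathbb N$, in the order of increasing $n$.

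We define $v$ on growing balls $D_j$ about the root, starting from $D_0=\emptyset$. Suppose $v$ is defined on $D_{j-1}$, and extend it provisionally by $q_j$. For $\lambda\in J_j$, the resulting operator differs from $L+\lambda q_j$ by an operator of rank at most $\#D_{j-1}$. So its spectrum in a fixed neighborhood of $I_j$ consists of at most $\#D_{j-1}$ eigenvalues. Therefore there is $\eta_j\le1/j$ such that, for all $\lambda\in J_j$ and $x\in D_{j-1}$,

$$\big|\{E\in I_j:\operatorname{Im}G_x(E+i\eta_j)>1/j\}\big|\le2^{-j}.$$

The Green function at the fixed height $\eta_j$ depends continuously on the potential in the product topology, uniformly for $(E,\lambda)\in I_j\times J_j$. So we can choose a ball $D_j\supsetneq D_{j-1}$ such that changing the potential outside $D_j$, within $[-1,1]$, changes these Green functions by at most $1/j$. We fix $v=q_j$ on $D_j\setminus D_{j-1}$.

The potential $v$ vanishes at infinity. Fix $\lambda\ne0$ and a vertex $x$. Every $E$ satisfies $(E,\lambda)\in I_j\times J_j$ for infinitely many $j$. By the Borel–Cantelli lemma, for almost every $E$ the Green function of $L+\lambda v$ satisfies $\operatorname{Im}G_x(E+i\eta_j)\le2/j$ for all but finitely many of these $j$. So $\operatorname{Im}G_x(E+i0)=0$ almost everywhere. As $x$ was arbitrary, $\sigma_{\rm ac}(L+\lambda v)=\emptyset$. ∎

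## 5 Open problems and remarks

We do not know whether the exponent $3/4$ in Theorem 1 is optimal. It cannot exceed one, because uniformly distributed i.i.d. potentials of size $CK\log K$ have pure point spectrum [AM, Ba]. The exponent comes from Hölder's inequality in Claim 1 of Subsection 3.2, where we control only the sum of $|\omega_{hh'}|$. A comparable bound for the sum of $|\omega_{hh'}|^{1/2}$ would replace the condition $\rho>K^{1/4}$ by $\rho>1$.

**Question 1.** Does Theorem 1 hold with $\Lambda_K$ replaced by $K-1$?

Regularity of the tree is essential in Lemma 3.5. A biregular tree with two different degrees is unimodular and has an eigenvalue. One may still ask about the continuous part.

**Question 2.** Can a unimodular tree of bounded degree, with all degrees at least three, have singular continuous spectrum for its adjacency operator?

Finally, the identity in Lemma 2.1 (2.) uses that two vertices are joined by only one path.

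**Question 3.** Does Theorem 1 have an analogue on regular hyperbolic tessellations of large degree?
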